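\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand\Eve{\mathsf{Eve}}
\newcommand\Adam{\mathsf{Adam}}
\newcommand\A{\mathcal A}
\newcommand\B{\mathcal B}
\newcommand\D{\mathcal D}
\newcommand\PP{\mathcal P}
\newcommand\game{\mathcal G}
\newcommand\N{\mathbb N}
\newcommand\End{\mathsf{End}}
\newcommand\Leaves{\mathsf{Leaves}}
\newcommand\Next{\mathsf{Next}}
\newcommand\NP{\mathsf{NP}}
\newcommand\PSPACE{\mathsf{PSPACE}}

\title{Checking History-Determinism of Parity Automata\\ in NP by Playing at Random}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

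\begin{abstract}
  An automaton over infinite words is history-deterministic if its choices can
  be resolved on the fly, without knowing the rest of the input. The
  strategies that do so may need exponential memory, so they do not give short
  certificates. For nondeterministic parity automata, deciding
  history-determinism was known to be $\NP$-hard and in $\PSPACE$. We show that
  it is $\NP$-complete, even for alternating automata. The proof trades memory
  for randomness. We show that a language has a history-deterministic
  alternating parity automaton with $n$ states if and only if it has a
  probabilistic parity automaton with $n$ states that is almost surely correct
  against an adaptive opponent. It also follows that a history-deterministic
  nondeterministic parity automaton with $n$ states can be resolved with $n$
  memory states updated at random, which is optimal up to a constant factor.
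\end{abstract}

\section{Introduction}

Reactive synthesis is usually solved as a game whose winning condition is given
by an automaton over infinite words. The automaton has to follow the play while
it is being built, which is why one normally determinises it first. Henzinger
and Piterman \cite{HP06} observed that less is needed. It is enough that a
player, $\Eve$, can choose the transitions while her opponent, $\Adam$, spells
a word, in such a way that the run is accepting whenever the word is in the
language. Such automata are called \emph{history-deterministic}, or \emph{good
  for games}, and a winning strategy of $\Eve$ is called a \emph{resolver}.

The complexity of recognising these automata has been studied since their
introduction. For parity automata, \cite{HP06} gives an exponential-time
algorithm. Polynomial time was reached for coB\"uchi automata by Kuperberg and
Skrzypczak \cite{KS15}, and for B\"uchi automata by Bagnol and Kuperberg
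\cite{BK18}, who conjectured a general characterisation by a game with two
tokens. Lehtinen and Prakash \cite{LP25} proved this conjecture. Their theorem
gives polynomial time for every fixed number of priorities, and $\PSPACE$ in
general. On the other side, Prakash \cite{Pra24} proved that the general
problem is $\NP$-hard. To our knowledge, the gap between $\NP$ and $\PSPACE$
has remained open. The notion extends to alternating automata \cite{BL19}, for
which an exponential-time algorithm is given in \cite{BKLS20}.

\begin{figure}[tbp]
  \centering
  \begin{tikzpicture}[>=latex,st/.style={draw,circle,minimum size=7mm}]
    \node[st] (1) at (0,0) {$1$};
    \node[st] (2) at (4.5,1.5) {$2$};
    \node[st] (3) at (4.5,-1.5) {$3$};
    \draw[->]
    (1) edge[bend left=22] node[above] {$\mathtt r,\mathtt s$} (2)
    (2) edge[bend left=18] node[below,pos=.3] {$\mathtt s$} (1)
    (2) edge node[right] {$\mathtt r$} (3)
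    (3) edge[bend left=22] node[below] {$\mathtt r$} (1)
    (2) edge[loop right] node {$\mathtt h$} (2)
    (3) edge[loop right] node {$\mathtt s,\mathtt h$} (3);
    \draw[->,dashed]
    (1) edge[loop left] node {$\mathtt h$} (1)
    (1) edge node[fill=white,inner sep=1pt] {$\mathtt h$} (2)
    (1) edge node[fill=white,inner sep=1pt] {$\mathtt h$} (3);
  \end{tikzpicture}
  \caption{The pebble automaton for $n=3$. A run is accepting if it takes
    finitely many dashed transitions.}
  \label{fig:pebbles}
\end{figure}

The obvious certificate for history-determinism is a resolver, but it can be
too large. Consider the following example, essentially from \cite{KS15}. There
are $n$ pebbles on positions $1,\dots,n$. Letter $\mathtt r$ rotates them,
letter $\mathtt s$ swaps the first two, and letter $\mathtt h$ hits the pebble
in position $1$. A word is in the language if some pebble is hit only finitely
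often. The automaton of Figure~\ref{fig:pebbles} follows one pebble, and may
switch to any pebble when the current one is hit. $\Eve$ wins by always
switching to the pebble that has been spared for the longest time. For this she
remembers an ordering of the pebbles, and every resolver needs $2^{\Omega(n)}$
memory states. Suppose instead that she switches to a pebble drawn uniformly at
random. If some pebble is never hit again, each switch finds it with
probability at least $1/n$, and she then keeps it for ever. She thus wins almost
surely, with no memory.

This is the mechanism by which Monmege, Parreaux and Reynier \cite{MPR20} trade
memory for randomness in shortest-path games (see \cite{CdAH04} for earlier
tradeoffs of this kind). When memory only serves to switch between memoryless
behaviours, they leave the switch to a coin, and they show that the coin can in
turn be replaced by memory. We carry this idea over to parity automata. The
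difficulty is that the behaviours between which to switch are no longer given.
They have to be extracted from the language, they are nested, and we must show
that there are few enough of them.

Several earlier works come close. Henzinger, Prakash and Thejaswini
\cite{HPT25} study randomised resolvers. They show that history-deterministic
coB\"uchi automata can be rearranged, with no more states, so that memoryless
random choices suffice, and that the existence of a memoryless randomised
resolver can be checked in $\NP$. Casares, L\"oding and Walukiewicz
\cite{CLW26} associate with every $\omega$-regular language a canonical
\emph{layered automaton}, which is history-deterministic and accepts every word
with probability $0$ or $1$ when run at random. The hierarchy that we build
below is a version of theirs, and we claim no novelty for it. What we add is
that it is no larger than \emph{any} history-deterministic parity automaton for
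the language, whatever the memory of its resolvers. Bounds of this kind were
known for nondeterministic coB\"uchi automata \cite{AK22}, for nondeterministic
B\"uchi automata \cite{AKL24}, and for nondeterministic parity automata
recognising Muller languages \cite{CCFL24}. We also show that the resulting
probabilistic automaton is a certificate that can be checked.

Section~\ref{sec:prelim} defines the models and states the results.
Section~\ref{sec:mem2coin} turns a history-deterministic automaton into a
probabilistic one with no more states, and Section~\ref{sec:coin2mem} goes in
the other direction. Section~\ref{sec:charac} derives a characterisation of
history-determinism, the $\NP$ upper bound, and the bounds on the memory of
randomised resolvers. We do not use the 2-token theorem.

\section{Parity automata: resolving choices with memory or with coins}
\label{sec:prelim}

We fix a finite alphabet $\Sigma$. The \emph{residuals} of
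$L\subseteq\Sigma^\omega$ are the languages $v^{-1}L=\{w\mid vw\in L\}$, for
$v\in\Sigma^*$. An $\omega$-regular language has finitely many residuals. A
bounded sequence of \emph{priorities} in $\N$ is \emph{accepting} if the least
priority occurring infinitely often is even, and \emph{rejecting} otherwise. We
write SCC for strongly connected component. An SCC is \emph{bottom} if no edge
leaves it.

An \emph{alternating parity automaton} $\A$ has a finite set $Q$ of states, an
initial state $q_0$ and, for all $q\in Q$ and $a\in\Sigma$, a formula
$\delta(q,a)$. This formula is a finite tree built with $\vee$ and $\wedge$
from \emph{atoms} $(k,q')\in\N\times Q$. The automaton is
\emph{nondeterministic} if $\wedge$ does not occur. Missing transitions, and
the constants true and false, are represented by sink states.

A \emph{round} from $q$ on letter $a$ goes down the tree $\delta(q,a)$, with
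$\Eve$ choosing at disjunctions and $\Adam$ at conjunctions. When it reaches an
atom $(k,q')$, it produces priority $k$ and the next round starts from $q'$. A
sequence of rounds is a \emph{run}. In the \emph{acceptance game} of a word $w$
from $q$, the rounds follow the letters of $w$, and $\Eve$ wins if the run is
accepting. This parity game is determined. We let $L_q$ be the set of words for
which $\Eve$ wins it. This language is $\omega$-regular, and $\A$
\emph{recognises} $L_{q_0}$.

\subsection{History-deterministic automata}

In \emph{$\Eve$'s letter game} from $q$, $\Adam$ chooses a letter before each
round. $\Eve$ wins if the word is not in $L_q$ or the run is accepting. In
\emph{$\Adam$'s letter game} from $q$, $\Eve$ chooses the letters. $\Adam$ wins
if the word is in $L_q$ or the run is rejecting. The automaton is
\emph{history-deterministic} if both players win their own letter game from
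$q_0$. For a nondeterministic automaton, $\Adam$ always wins his, so we recover
the definition of the introduction.

Games on finite graphs with $\omega$-regular winning conditions, such as the
letter games, are determined, and the winner has a finite-memory winning
strategy \cite{BL69}. We present such a strategy by a finite set $X$ of memory
states. In a round from $q$ on letter $a$, started with memory $x\in X$, the
choice at each node depends only on $(q,x,a)$. The next memory state depends
only on $(q,x,a)$ and on the branch followed in $\delta(q,a)$. Strategies are
deterministic unless we say otherwise.

\subsection{Coin automata}

A \emph{coin automaton} $\PP$ is a probabilistic parity automaton with uniform
distributions. It has a finite set $S$ of states, an initial state, a non-empty
set $\Next(s,a)\subseteq S$ for all $s\in S$ and $a\in\Sigma$, and a priority
for each transition $(s,a,s')$ with $s'\in\Next(s,a)$. On reading $a$ in $s$,
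it draws its next state uniformly in $\Next(s,a)$.

An \emph{opponent} is a function that chooses the next letter from the letters
and states seen so far. We say that $\PP$ \emph{tracks} $L$ if, against every
opponent, almost surely,
\[
  \text{the run of $\PP$ is accepting}\iff\text{the word is in $L$}.
\]
A fixed word is a particular opponent, so $\PP$ tracks at most one language. We
think of the draws as determined by a sequence of independent uniform
variables, the \emph{coins} of $\PP$. By Fubini's theorem, what holds almost
surely against all opponents also holds almost surely against opponents that
use independent coins of their own.

\subsection{Contribution}

Our first result says that the two ways of resolving choices need the same
number of states.

\begin{theorem}\label{thm:size}
  An $\omega$-regular language is recognised by a history-deterministic
  alternating parity automaton with at most $n$ states if and only if it is
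  tracked by a coin automaton with at most $n$ states.
\end{theorem}

Its direct implication provides the certificates for our main result, in which
the number of priorities is part of the input.

\begin{theorem}\label{thm:np}
  Deciding whether a parity automaton is history-deterministic is
  $\NP$-complete, both for nondeterministic and for alternating automata.
\end{theorem}

For the next two sections, we fix an $\omega$-regular language $L$.

\section{Simulating memory with coins}
\label{sec:mem2coin}

This section proves the direct implication of Theorem~\ref{thm:size}.

\begin{proposition}\label{prop:mem2coin}
  If $L$ is recognised by a history-deterministic alternating parity automaton
  with $n$ states, then it is tracked by a coin automaton with at most $n$
  states.
\end{proposition}

We first build a coin automaton from $L$ alone. We then use the two winning
strategies of the history-deterministic automaton to count its states.

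\paragraph{A hierarchy of memoryless behaviours.}
An \emph{$L$-graph} is a finite set of vertices, with a partial function
$(t,a)\mapsto t\cdot a$ giving its edges, and a residual $L_t$ of $L$ for each
vertex $t$, such that $L_{t\cdot a}=a^{-1}L_t$ whenever $t\cdot a$ is defined.
A \emph{path} is a pair $(t,w)$ where the finite or infinite word $w$ can be
read from $t$. We let $F(t)$ be the set of finite words that can be read from
$t$. An infinite path $(t,w)$ is \emph{positive} if $w\in L_t$, and
\emph{negative} otherwise. A path and its suffixes have the same sign. We say
that even priorities \emph{match} the positive sign, and odd priorities the
negative sign.

A \emph{block} is a strongly connected $L$-graph with at least one edge. An
$L$-graph $U$ \emph{refines} an $L$-graph $T$ if it comes with a map
$f\colon U\to T$ such that $L_{f(u)}=L_u$, and $f(u\cdot a)=f(u)\cdot a$
whenever $u\cdot a$ is defined. A \emph{lift} of a path $(t,w)$ of $T$ is then
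a path $(u,w)$ of $U$ with $f(u)=t$.

\begin{lemma}\label{lem:sign}
  $(i)$ Every block $T$ has a finite path, called a \emph{witness}, such that
  all infinite paths of $T$ containing it infinitely often have the same sign.
  This sign does not depend on the witness, and is called the \emph{sign of
    $T$}. $(ii)$ There is a bound on the length of the sequences of blocks in
  which each block refines the previous one and has the opposite sign.
\end{lemma}
\begin{proof}
  Fix a complete deterministic parity automaton $\D$ for $L$. Let $\D\otimes T$
  be the $L$-graph of pairs $(d,t)$ with $L_d=L_t$, where
  $(d,t)\cdot a=(d\cdot a,t\cdot a)$ whenever $t\cdot a$ is defined. Its edges
  carry the priorities of $\D$. Since $T$ is a block, every bottom SCC of
  $\D\otimes T$ has an edge, and contains a pair $(d,t)$ for every $t\in T$.

  $(i)$ Take $(d,t)$ and $(d',t)$ in two bottom SCCs. Build a path $(t,w)$ of
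  $T$ by extending it alternately so that the path from $(d,t)$ traverses all
  edges of the first SCC, and so that the path from $(d',t)$ traverses all
  edges of the second. The least priorities of both SCCs match the sign of
  $(t,w)$. Hence the least priorities of all bottom SCCs have the same parity.

  Now fix $t$ and build a finite path $g$ from $t$ as follows. For each $d$
  with $L_d=L_t$ in turn, extend $g$ so that the corresponding path from
  $(d,t)$ enters a bottom SCC and traverses all its edges. If an infinite path
  of $T$ contains $g$ infinitely often, any of its lifts to $\D\otimes T$ ends
  in a bottom SCC and traverses all its edges infinitely often. So $g$ is a
  witness, and the sign is matched by the least priority of every bottom SCC.
  Two witnesses give the same sign, since some path contains both infinitely
  often.

  $(ii)$ Among the bottom SCCs of $\D\otimes T$, let $Z$ be one whose least
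  priority is greatest, and call this priority the rank of $T$. Let $U$ be a
  block of the opposite sign that refines $T$. Choose $u\in U$ and $d$ with
  $(d,f(u))\in Z$. A bottom SCC of $\D\otimes U$ reachable from $(d,u)$ is
  mapped into $Z$. Its least priority is thus at least the rank of $T$, and it
  has the other parity. So the rank of $U$ is greater than that of $T$. As
  ranks are priorities of $\D$, the claim follows.
\end{proof}

The next lemma describes the paths of a block that do not have its sign. Its
proof is the classical argument for minimal deterministic presentations of
sofic shifts \cite{Fis75}.

\begin{lemma}\label{lem:children}
  Every block $T$ is refined by an $L$-graph $\widehat T$ that is a disjoint
  union of zero or more blocks of the opposite sign, called the \emph{children}
  of $T$, with the following properties.
  \begin{description}
  \item[Covering.] Every infinite path of $T$ whose sign is not that of $T$ has
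    a suffix that lifts to $\widehat T$.
  \item[Reduction.] If $u,u'\in\widehat T$ satisfy $f(u)=f(u')$ and
    $F(u)=F(u')$, then $u=u'$.
  \item[Synchronisation.] For a finite path $\mu$ of $T$, let $\End(\mu)$ be
    the set of last vertices of its lifts to $\widehat T$. For every child $U$,
    there is a path $\mu_U$ such that $\End(\mu_U)$ consists of a single
    vertex, which belongs to $U$.
  \end{description}
\end{lemma}
\begin{proof}
  Consider the strongly connected subgraphs of $\D\otimes T$ that have an edge
  and whose least priority does not match the sign of $T$. Each is a block
  refining $T$. It has the opposite sign, as shown by a path containing its
  witness and all its edges infinitely often. The disjoint union of these
  blocks is covering: lift a path to $\D\otimes T$ and take the edges that
  occur infinitely often. We may therefore choose, among the covering disjoint
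  unions of blocks of the opposite sign refining $T$, one with the fewest
  vertices. Call it $\widehat T$, and let $u\neq u'$ be vertices of
  $\widehat T$ with $f(u)=f(u')$.

  $(a)$ \emph{If $u$ and $u'$ are in different children $U$ and $U'$, then
    $F(u)\not\subseteq F(u')$.} Indeed, every infinite path of $U$ has the form
  $(u\cdot v,w)$. If the inclusion held, $(u'\cdot v,w)$ would be a path of
  $U'$ lifting the same path of $T$, and $U$ could be removed.

  $(b)$ \emph{If $u$ and $u'$ are in the same child $U$, then
    $F(u)\neq F(u')$.} Otherwise, identify the vertices of $U$ that have the
  same images by $f$ and by $F$. This equivalence is compatible with the edges,
  so the quotient is a smaller block refining $T$, and its paths are exactly
  the images of the paths of $U$. It has the sign of $U$, because some path of
  $U$ contains infinitely often both a witness of $U$ and a preimage of a
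  witness of the quotient. It could thus replace $U$.

  Reduction follows from $(a)$ and $(b)$. For synchronisation, choose $\mu$
  with $|\End(\mu)|$ minimal among the paths such that $\End(\mu)$ meets $U$.
  Suppose that $\End(\mu)$ contains $u\in U$ and $u'\neq u$. By $(a)$ and
  $(b)$, possibly after exchanging $u$ and $u'$ when both are in $U$, there is
  a word $v\in F(u)\setminus F(u')$. Then $\End(\mu v)$ meets $U$ and is
  smaller than $\End(\mu)$, a contradiction.
\end{proof}

We now define the \emph{hierarchy} of $L$. Level $0$ is the $L$-graph whose
vertices are the residuals of $L$, with all edges defined. Its blocks are its
SCCs that have an edge. Level $j+1$ is the disjoint union of the graphs
$\widehat T$, for all blocks $T$ of level $j$. By Lemma~\ref{lem:sign}$(ii)$,
only finitely many levels are non-empty.

Calling $f(u)$ the \emph{parent} of $u$ turns the set of all vertices into a
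forest, whose roots form level $0$. A vertex counts as its own ancestor. We let
$\Leaves(t)$ be the non-empty set of leaves having $t$ as an ancestor, and
$\ell$ be the total number of leaves.

\paragraph{Definition of a coin automaton.}
The states of $\PP_L$ are the leaves. Its initial state is any leaf whose root
is the residual $L$. Given a leaf $s$ and a letter $a$, let $t$ be the ancestor
of $s$ of greatest level such that $t\cdot a$ is defined. Its level $j$ is
called the \emph{level of the step}. We let
\[
  \Next(s,a)=\Leaves(t\cdot a).
\]
All these transitions have priority $2j$ if $t$ lies in a positive block, and
$2j+1$ otherwise. The automaton thus keeps following all the blocks that can
read the letter, and draws the deeper ones again.

\begin{example}
  For the pebble language, level $0$ has a single vertex. It forms a negative
  block, and any word that hits all the pebbles is a witness. We can take a
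  single child, made of the plain transitions of Figure~\ref{fig:pebbles}. It is
  positive and has no children. A word that hits all pebbles but one is
  synchronising. Then $\PP_L$ is the random strategy of the introduction.
\end{example}

We prove that $\PP_L$ is correct in a form that will serve again in
Section~\ref{sec:coin2mem}.

\begin{lemma}\label{lem:random}
  Consider a random sequence $s_0a_0s_1a_1\cdots$ of transitions of $\PP_L$
  from its initial state, and let $w=a_0a_1\cdots$. Suppose that, at every step
  of odd priority, $s_{i+1}$ is uniform in $\Next(s_i,a_i)$ conditionally on
  $s_0a_0\cdots s_ia_i$. Then, almost surely, $w\notin L$ or the run is
  accepting. If the same assumption holds for the steps of even priority, then,
  almost surely, $w\in L$ or the run is rejecting. In particular, $\PP_L$
  tracks $L$.
\end{lemma}
\begin{proof}
  We prove the first claim, the second being symmetric. If step $i$ has level
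  at least $j$, then $s_i$ and $s_{i+1}$ have ancestors at level $j$, joined by
  an edge labelled $a_i$. In particular, all ancestors of $s_i$ carry the
  residual $(a_0\cdots a_{i-1})^{-1}L$.

  Suppose that $w\in L$ and that the least priority seen infinitely often is
  $2j+1$. From some point on, all steps have level at least $j$, so the
  ancestors at level $j$ form an infinite path. This path eventually stays in
  one block, which is negative since priority $2j+1$ recurs. The path itself is
  positive since $w\in L$. By covering, there are $N\in\N$ and a vertex $u$ of
  level $j+1$ such that, for all $i\geq N$, the vertex
  $u_i=u\cdot a_N\cdots a_{i-1}$ is defined and $f(u_i)$ is an ancestor of
  $s_i$. There are countably many pairs $(N,u)$, so it suffices to show that
  this situation has probability $0$ for a fixed pair.

  Call a step $i\geq N$ a \emph{trial} if it has priority $2j+1$, the vertex
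  $u_{i+1}$ is defined, and $f(u_i)$ is an ancestor of $s_i$. This depends only
  on $s_0a_0\cdots s_ia_i$. The trial \emph{succeeds} if
  $s_{i+1}\in\Leaves(u_{i+1})$. In a trial,
  $\Next(s_i,a_i)=\Leaves(f(u_{i+1}))$ contains $\Leaves(u_{i+1})$, so the
  conditional probability of success is at least $1/\ell$. Hence the
  probability that there are infinitely many trials and no success is $0$. In
  the situation above, there are infinitely many trials. None succeeds: after a
  success, $u_i$ would remain an ancestor of $s_i$ for ever, and all later
  steps would have level at least $j+1$.
\end{proof}

\paragraph{Counting the leaves.}
It remains to bound $\ell$. We use the following observation.

\begin{lemma}\label{lem:count}
  Suppose that each vertex $t$ of the hierarchy is given a non-empty subset
  $Q_t$ of a set $Q$, with $Q_u\subseteq Q_{f(u)}$ for all non-root $u$. Suppose
  also that distinct roots, and distinct vertices with the same parent, have
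  disjoint sets. Then $\ell\leq|Q|$.
\end{lemma}
\begin{proof}
  Two distinct leaves have distinct ancestors that are both roots or have the
  same parent. Their sets are therefore disjoint.
\end{proof}

Let $\A$ be a history-deterministic automaton for $L$. Let $\sigma$ and $\tau$
be winning strategies of $\Eve$ and $\Adam$ in their letter games, with finite
sets $X$ and $Y$ of memory states. A \emph{configuration} is a triple
$(q,x,y)\in Q\times X\times Y$ such that $\sigma$ started with memory $x$ wins
$\Eve$'s letter game from $q$, and $\tau$ started with memory $y$ wins
$\Adam$'s letter game from $q$. The initial triple is a configuration.

From a configuration $(q,x,y)$, a round on letter $a$ played with $\sigma$ and
$\tau$ produces a priority and a triple $(q',x',y')$. Every run from $(q',x')$
that conforms to $\sigma$ and reads a word of $a^{-1}L_q$ is accepting. Every
run from $(q',y')$ that conforms to $\tau$ and reads a word outside
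$a^{-1}L_q$ is rejecting. Therefore
\begin{equation}\label{eq:residual}
  L_{q'}=a^{-1}L_q\quad\text{and $(q',x',y')$ is a configuration.}
\end{equation}

Given an $L$-graph $G$, a \emph{$G$-tuple} is a tuple $(q,x,y,t)$ where
$(q,x,y)$ is a configuration, $t\in G$ and $L_q=L_t$. If $t\cdot a$ is defined,
this tuple has a \emph{move} to the $G$-tuple $(q',x',y',t\cdot a)$, labelled
by $a$ and by the priority of the round. A set $W$ of $G$-tuples is
\begin{itemize}
\item \emph{closed} if all moves from $W$ lead to $W$;
\item \emph{rectangular} if $(q,x,y,t)\in W$ and $(q,x',y',t')\in W$ imply
  $(q,x,y',t')\in W$;
\item \emph{separated} if $(q,x,y,t)\in W$ and $(q,x',y',t')\in W$ imply
  $t=t'$.
\end{itemize}
An \emph{embedding} of $G$ is a closed, rectangular and separated set of
$G$-tuples in which every vertex of $G$ occurs. Since it is separated, the
notion of embedding is symmetric in the two players. Note also that, in a
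closed set, if one vertex of a block occurs then all of them do. We then say
that the set \emph{meets} the block.

The next lemma is the main step of the proof. A resolver may well use one state
of $\A$ for several vertices of $\widehat T$, and tell them apart with its
memory. We show that it cannot do so everywhere.

\begin{lemma}\label{lem:embedding}
  Let $W_T$ be an embedding of a block $T$. Then $\widehat T$ has an embedding
  contained in
  \[
    W_0=\{(q,x,y,u)\mid u\in\widehat T,\ (q,x,y,f(u))\in W_T\}.
  \]
\end{lemma}
\begin{proof}
  We assume that $T$ is positive, so that its children are negative. The other
  case is obtained by exchanging the two players (also in the definition of
  rectangular sets), the two signs and the two parities.

  As $W_T$ is separated, a state $q$ occurring in it determines a vertex
  $t(q)\in T$, and $f(u)=t(q)$ for all $(q,x,y,u)\in W_0$. The set $W_0$ is
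  closed and rectangular, and meets every child. It is thus enough to prove the
  following claim, which we do by induction on $|W|$.
  \begin{quote}
    \emph{Every closed rectangular set $W\subseteq W_0$ has a closed,
      rectangular and separated subset that meets the same children as $W$.}
  \end{quote}

  This is clear if $W$ is empty. Otherwise, let $e$ be the least priority of a
  move in $W$. We project $W$ and its moves in two ways. The graph
  $\Gamma_\Eve$ is obtained by keeping $(q,x)$, and the graph $\Gamma_\Adam$ by
  keeping $(q,y,u)$. Consecutive edges of these graphs need not come from
  consecutive moves. However, each graph retains the memory of its player,
  which gives the following two facts.
  \begin{itemize}
  \item A path of $\Gamma_\Eve$ from $(q,x)$ is a run conforming to $\sigma$.
    If it is infinite and reads a word of $L_q$, it is accepting. Through
    $q\mapsto t(q)$, it projects to a path of $T$.
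  \item A path of $\Gamma_\Adam$ from $(q,y,u)$ is a run conforming to $\tau$.
    If it is infinite and reads a word outside $L_q$, it is rejecting. It
    projects to a path of $\widehat T$ from $u$. Since $W$ is closed, every
    path of $\widehat T$ from $u$ is obtained in this way.
  \end{itemize}
  Moreover, if a set of vertices of one of these graphs is closed under edges,
  then its preimage in $W$ is closed and rectangular. We distinguish three
  cases.

  \medskip\noindent\emph{Case 1: $\Gamma_\Eve$ is not strongly connected.} Let
  $W_1$ be the preimage of a bottom SCC of $\Gamma_\Eve$. Let $W_2$ be the set
  of tuples of $W$ whose last component lies in a child that $W_1$ does not
  meet. Both sets are closed, rectangular and smaller than $W$, and together
  they meet the same children as $W$. No state occurs in both. Indeed, if
  $(q,x,y,u)\in W_1$ and $(q,x',y',u')\in W$, then $(q,x,y',u')$ is in $W$,
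  hence in $W_1$, so $W_1$ meets the child of $u'$. Apply the induction
  hypothesis to $W_1$ and to $W_2$. The two resulting sets share no state, so
  their union is still closed, rectangular and separated.

  \medskip\noindent\emph{Case 2: $e$ is even.} Let $Z$ be a bottom SCC of
  $\Gamma_\Adam$, and let $U$ be the child to which it projects. There is an
  infinite path in $Z$ that traverses all edges of $Z$ infinitely often, and
  whose projection contains a witness of $U$ infinitely often. As $U$ is
  negative, this projection is negative, so the run is rejecting. The least
  priority of $Z$ is thus odd, and no edge of $Z$ has priority $e$. Let $W_1$
  be the preimage of the union of all bottom SCCs of $\Gamma_\Adam$. It is
  closed and rectangular, and meets the same children as $W$. It is smaller
  than $W$ since it has no move of priority $e$. We conclude by the induction
  hypothesis.

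  \medskip\noindent\emph{Case 3: $\Gamma_\Eve$ is strongly connected and $e$ is
    odd.} For a finite path $\rho$ of $\Gamma_\Eve$, we write $\End(\rho)$ for
  the set $\End$ of its projection to $T$. We first show that
  \begin{equation}\label{eq:lift}
    \End(\rho)\neq\emptyset\quad\text{for every finite path $\rho$ of
      $\Gamma_\Eve$.}
  \end{equation}
  Otherwise, by strong connectivity, some infinite path of $\Gamma_\Eve$
  contains infinitely often both $\rho$ and an edge of priority $e$. No suffix
  of its projection lifts to $\widehat T$. By covering, this projection is
  positive, so the run is accepting. This is impossible since $e$ is odd and
  minimal.

  Let $W'$ be the set of tuples $(q,x,y,u)\in W$ such that some path $\rho$ of
  $\Gamma_\Eve$ ends in $(q,x)$ and satisfies $\End(\rho)=\{u\}$. We check that
  $W'$ has the required properties.

  It is closed: extending $\rho$ by the image of a move on $a$ from
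  $(q,x,y,u)$ turns $\End(\rho)$ into $\{u\cdot a\}$.

  It meets every child $U$ that $W$ meets. Indeed, $\mu_U$ has a lift starting
  in a vertex of $U$. Starting from a tuple of $W$ with this vertex and
  following the moves along this lift, we reach a tuple of $W'$.

  It is separated. Let $(q,x,y,u)$ and $(q,x',y',u')$ be in $W'$, and let
  $\rho$ end in $(q,x)$ with $\End(\rho)=\{u\}$. As $W$ is rectangular, it
  contains $(q,x,y',u')$. For every $v\in F(u')$, the moves from this tuple
  give a path $\rho'$ of $\Gamma_\Eve$ that starts in $(q,x)$ and reads $v$. By
  \eqref{eq:lift}, the projection of $\rho\rho'$ has a lift. This lift is in
  $u$ at the end of $\rho$, so $v\in F(u)$. Hence $F(u')\subseteq F(u)$, and
  equality holds by symmetry. Since $f(u)=t(q)=f(u')$, reduction gives $u=u'$.

  Finally, $W'$ is rectangular, because it is separated, $W$ is rectangular,
  and the condition defining $W'$ does not involve $y$.
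\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mem2coin}]
  For a root $t$, let $Q_t=\{q\mid L_q=L_t\}$. These sets are pairwise
  disjoint. By \eqref{eq:residual}, every residual of $L$ is equal to $L_q$ for
  some configuration $(q,x,y)$, so they are non-empty.

  For a block $T$ of level $0$, the set $W_T$ of all $T$-tuples is an
  embedding. It is separated because the vertices of $T$ are distinct
  residuals, and rectangular because the conditions on $x$ and on $y$ in a
  configuration are independent. Going through the levels in order,
  Lemma~\ref{lem:embedding} turns the embedding $W_T$ of each block $T$ into an
  embedding of $\widehat T$, whose restriction to a child $U$ is an embedding
  $W_U$ of $U$. For $u\in U$, let $Q_u$ be the set of states that occur with
  $u$ in $W_U$. It is non-empty and included in $Q_{f(u)}$. Vertices with the
  same parent belong to the same graph $\widehat T$, whose embedding is
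  separated, so their sets are disjoint.

  By Lemma~\ref{lem:count}, $\PP_L$ has $\ell\leq n$ states. It tracks $L$ by
  Lemma~\ref{lem:random}.
\end{proof}

\section{Simulating coins with memory}
\label{sec:coin2mem}

We now prove the converse implication of Theorem~\ref{thm:size}. It is not
needed for Theorem~\ref{thm:np}.

\begin{proposition}\label{prop:coin2mem}
  If $L$ is tracked by a coin automaton with $n$ states, then it is recognised
  by a history-deterministic alternating parity automaton with at most $n$
  states.
\end{proposition}

As in \cite{CLW26}, we hand each draw of $\PP_L$ to the player who is harmed by
its priority. Let $\B_L$ have the same states and initial state as $\PP_L$. If
the transitions from $s$ on $a$ have priority $k$, then $\delta(s,a)$ is the
disjunction of the atoms $(k,s')$, for $s'\in\Next(s,a)$, when $k$ is odd, and
their conjunction when $k$ is even.

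\begin{lemma}\label{lem:BL}
  The automaton $\B_L$ recognises $L$ and is history-deterministic.
\end{lemma}
\begin{proof}
  Consider the game on $\B_L$ in which $\Adam$ chooses the letters, and $\Eve$
  wins if the word is not in $L$ or the run is accepting. By
  Lemma~\ref{lem:random}, uniform random choices beat every strategy of $\Adam$
  almost surely. So he has no winning strategy, and by determinacy $\Eve$ has
  one. Symmetrically, when $\Eve$ chooses the letters, $\Adam$ can ensure that
  the word is in $L$ or the run is rejecting. Playing these strategies on fixed
  words shows that $\B_L$ recognises $L$. The two games are then its letter
  games.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coin2mem}]
  Let $\PP$ track $L$ with $n$ states, which we may assume to be all reachable.
  By Lemma~\ref{lem:BL}, it suffices to show that $\ell\leq n$. If a word $v$
  leads to $s$ with positive probability, then $\PP$ started in $s$ tracks
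  $v^{-1}L$, since an opponent can begin by playing $v$. We call this language
  $L_s$.

  Given an $L$-graph, we consider the pairs $(s,t)$ with $L_s=L_t$. There is a
  move from $(s,t)$ to $(s',t\cdot a)$ whenever $t\cdot a$ is defined and
  $s'\in\Next(s,a)$. As before, a set of pairs is closed if no move leaves it,
  and separated if $s$ determines $t$. For a block of level $0$, the set of all
  pairs is non-empty, closed and separated.

  Let $W_T$ be a non-empty, closed and separated set for a block $T$. For each
  child $U$, choose a bottom SCC $W_U$ of the closed set
  $\{(s,u)\mid u\in U,\ (s,f(u))\in W_T\}$. An opponent can \emph{wander} in
  $W_U$: he keeps a current vertex $u$, and draws each letter uniformly among
  those that $u$ can read. This is an irreducible Markov chain on $W_U$. Almost
  surely, it takes all moves of $W_U$, and follows every finite path of $U$,
  infinitely often. Hence the least priority of $W_U$ matches the sign of $U$.

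  We claim that the union of the sets $W_U$ is separated. Otherwise, there are
  $(s,u)\in W_U$ and $(s,u')\in W_{U'}$ with $u\neq u'$, where possibly $U=U'$.
  As $W_T$ is separated, $f(u)=f(u')$. By reduction, we may assume that there
  is a word $v\in F(u')\setminus F(u)$. From $s$, let the opponent repeat the
  following two phases, each of which ends almost surely.
  \begin{enumerate}
  \item From $(s,u)$, he wanders in $W_U$ until he has taken all its moves,
    followed a lift of $\mu_U$, and then come back to $(s,u)$.
  \item He replaces $u$ by $u'$, plays $v$, and wanders in $W_{U'}$ until he
    has taken all its moves and come back to $(s,u')$. He then replaces $u'$ by
    $u$.
  \end{enumerate}
  The resulting word labels a path of $T$ from $f(u)$. In each repetition, the
  factor going from the beginning of $\mu_U$ to the end of $v$ has no lift,
  because a lift would have to read $v$ from $u$. By covering, the path has the
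  sign of $T$. But the least priority seen infinitely often is the least
  priority of $W_U$ or of $W_{U'}$, which matches the opposite sign. This
  contradicts the fact that $\PP$ tracks $L_s$ from $s$.

  We thus obtain sets $W_U$ at all levels. Lemma~\ref{lem:count} applies, with
  $Q_t=\{s\mid L_s=L_t\}$ for the roots and $Q_u=\{s\mid(s,u)\in W_U\}$ for the
  other vertices.
\end{proof}

Theorem~\ref{thm:size} follows. The proof also shows that $\B_L$ has the least
number of states among all history-deterministic alternating parity automata
for $L$.

\section{Characterisation of history-determinism}
\label{sec:charac}

We now use a coin automaton as the memory of a resolver. This follows
\cite{BKKS13}, where a deterministic automaton for the language plays this
role.

Given an alternating parity automaton $\A$ and a coin automaton $\PP$, we
define two turn-based stochastic games. Both start from the two initial states.
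At each turn a letter is chosen, $\PP$ draws its transition on this letter, and
the players play a round of $\A$ on the same letter. Both players see
everything.
\begin{itemize}
\item In $\game_\Eve(\A,\PP)$, $\Adam$ chooses the letters. $\Eve$ wins if the
  run of $\PP$ is rejecting or the run of $\A$ is accepting.
\item In $\game_\Adam(\A,\PP)$, $\Eve$ chooses the letters. $\Adam$ wins if the
  run of $\PP$ is accepting or the run of $\A$ is rejecting.
\end{itemize}
The positions are the pairs $(q,s)$, the triples $(q,s,a)$, and the pairs made
of a node of $\delta(q,a)$ and a transition $(s,a,s')$ of $\PP$. There are
polynomially many of them. A position whose node is an atom carries one
priority of $\A$ and one of $\PP$. A strategy is \emph{memoryless} if it depends
only on the position.

Each winning condition is a union of two parity conditions, and hence a Rabin
condition. We can therefore use the following result.

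\begin{proposition}[\cite{CdAH05}]\label{prop:rabin}
  In a finite turn-based stochastic game, a player who can satisfy a Rabin
  condition almost surely from a position can do so with a deterministic
  memoryless strategy.
\end{proposition}

In the last two assertions below, $\PP$ is not assumed to track any language.
A verifier will thus only have to check the two games.

\begin{proposition}\label{prop:charac}
  For an alternating parity automaton $\A$ with $n$ states, these three
  assertions are equivalent:
  \begin{enumerate}
  \item\label{it:hd} $\A$ is history-deterministic;
  \item\label{it:small} for some coin automaton $\PP$ with at most $n$ states,
    $\Eve$ wins $\game_\Eve(\A,\PP)$ and $\Adam$ wins $\game_\Adam(\A,\PP)$
    almost surely, with deterministic memoryless strategies;
  \item\label{it:any} for some coin automaton $\PP$, $\Eve$ wins
    $\game_\Eve(\A,\PP)$ and $\Adam$ wins $\game_\Adam(\A,\PP)$ almost surely.
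  \end{enumerate}
\end{proposition}
\begin{proof}
  Let $L$ be the language of $\A$. Clearly \ref{it:small} implies \ref{it:any}.

  For $\ref{it:hd}\Rightarrow\ref{it:small}$, Proposition~\ref{prop:mem2coin}
  gives a coin automaton $\PP$ with at most $n$ states that tracks $L$. In
  $\game_\Eve(\A,\PP)$, let $\Eve$ ignore $\PP$ and follow a winning strategy
  of her letter game. Once a strategy of $\Adam$ is fixed, each letter is a
  function of the past run of $\PP$, so the letters are chosen by an opponent.
  Almost surely, if the run of $\PP$ is accepting then the word is in $L$, and
  the run of $\A$ is then accepting. So $\Eve$ wins almost surely, and
  Proposition~\ref{prop:rabin} gives her a deterministic memoryless strategy.
  The argument for $\Adam$ is symmetric.

  For $\ref{it:any}\Rightarrow\ref{it:hd}$, let $\sigma$ and $\tau$ be almost
  surely winning for $\Eve$ and $\Adam$ in their respective games. We first
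  show that
  \begin{equation}\label{eq:fixed}
    \text{$\PP$ accepts a fixed word $w$ with probability $1$ if $w\in L$, and
      $0$ otherwise.}
  \end{equation}
  If $w\in L$, let $\Eve$ play against $\tau$ by spelling $w$ and following a
  winning strategy of the acceptance game. The run of $\A$ is accepting, so the
  run of $\PP$ is almost surely accepting. The case $w\notin L$ is symmetric.

  Suppose now that $\Eve$ does not win her letter game. By determinacy, $\Adam$
  has a winning strategy $\alpha$ in this game. Take two copies $\PP_1$ and
  $\PP_2$ of $\PP$, with independent coins. We build one word $w$, read by both
  copies, and two runs of $\A$ on $w$.
  \begin{itemize}
  \item The word $w$ and the first run are the outcome of
    $\game_\Eve(\A,\PP_1)$ when $\Eve$ follows $\sigma$ and $\Adam$ follows
    $\alpha$.
  \item In the second run, $\Eve$ follows $\sigma$ while looking at $\PP_2$,
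    and $\Adam$ follows $\tau$ while looking at $\PP_1$.
  \end{itemize}
  Since $\alpha$ is winning, $w$ is always in $L$ and the first run is always
  rejecting. As $\sigma$ wins almost surely, the run of $\PP_1$ is almost
  surely rejecting. On the other hand, $w$ is independent of the coins of
  $\PP_2$. By \eqref{eq:fixed}, the run of $\PP_2$ is almost surely accepting.

  Fix the coins of $\PP_1$. The letters and the choices of $\Adam$ in the
  second run then form a strategy in $\game_\Eve(\A,\PP_2)$, played against
  $\sigma$. By Fubini's theorem, the second run is almost surely accepting. Fix
  instead the coins of $\PP_2$. The letters and the choices of $\Eve$ in the
  second run then depend only on the past of this run and of the run of
  $\PP_1$. They form a strategy in $\game_\Adam(\A,\PP_1)$, played against
  $\tau$. So the second run is also almost surely rejecting, a contradiction.

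  Hence $\Eve$ wins her letter game. Symmetrically, $\Adam$ wins his.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
  The problem is $\NP$-hard already for nondeterministic parity automata
  \cite{Pra24}. For the upper bound, we guess the coin automaton and the two
  memoryless strategies of assertion~\ref{it:small}. The coin automaton has at
  most $n^2|\Sigma|$ transitions. Renumbering its priorities while preserving
  their order and parity, we may assume that they are at most $2n^2|\Sigma|$.
  The certificate thus has polynomial size.

  We explain how to check the strategy of $\Eve$; that of $\Adam$ is checked
  symmetrically. Fixing it leaves a Markov decision process controlled by
  $\Adam$. Recall that an \emph{end component} is a strongly connected set of
  positions in which he can stay for ever with certainty. Under any strategy,
  the positions visited infinitely often almost surely form an end component.
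  Conversely, for every reachable end component, he can make it the set of
  positions visited infinitely often with positive probability. Maximal end
  components are computable in polynomial time (see
  \cite[Section~10.6]{BaierKatoen} for these facts).

  The strategy therefore fails exactly when some reachable end component has an
  even least priority $e$ for $\PP$ and an odd least priority $o$ for $\A$. For
  each of the polynomially many pairs $(e,o)$, we compute the maximal end
  components among those that avoid all positions with a priority below $e$ for
  $\PP$ or below $o$ for $\A$. We then test whether one of them is reachable in
  the whole process, and contains both priority $e$ of $\PP$ and priority $o$
  of $\A$.
\end{proof}

We finish with the memory of resolvers of a nondeterministic automaton. A
\emph{randomised resolver with $m$ memory states} draws, in each round, the
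transition and its next memory state from a distribution that depends on the
current state, memory state and letter. It must win $\Eve$'s letter game almost
surely against every strategy of $\Adam$.

\begin{corollary}\label{cor:memory}
  Every history-deterministic nondeterministic parity automaton with $n$ states
  has a randomised resolver with at most $n$ memory states. It is also
  equivalent to a nondeterministic parity automaton with at most $n^2$ states
  in which choosing transitions uniformly at random is a randomised resolver.
\end{corollary}
\begin{proof}
  Take $\PP$ and the strategy of $\Eve$ from assertion~\ref{it:small}, with
  $\PP$ tracking the language as in the proof of
  $\ref{it:hd}\Rightarrow\ref{it:small}$. The resolver simulates $\PP$ in its
  memory and follows this strategy. Even if $\Adam$ sees the memory, almost
  surely a word of the language makes the run of $\PP$ accepting, and hence
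  that of $\A$ too.

  For the second claim, take the pairs $(q,s)$ as states. On letter $a$, there
  is one transition for each $s'\in\Next(s,a)$. It leads to $(q',s')$ with
  priority $k$, where $(k,q')$ is the atom that the strategy chooses after this
  draw. Runs of this automaton project to runs of $\A$ with the same
  priorities, so it accepts no additional word. Uniform choices reproduce the
  resolver above.
\end{proof}

The next example shows that a linear number of memory states can be necessary,
even if the memory is hidden from $\Adam$.

\begin{example}
  Let $k\geq2$ and $\Sigma=\{1,\dots,k,\#\}$. Let $L$ consist of the words with
  infinitely many factors of the form $i\#i$, where $1\leq i\leq k$. It has a
  deterministic parity automaton $\D$ with $2k+1$ states. We add an initial
  state $r$ and states $r_1,\dots,r_k$, whose transitions have odd priority.
  State $r$ loops on all numbers, and goes to any $r_i$ on $\#$. State $r_i$
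  goes to the initial state of $\D$ on $i$, and to $r$ on all other letters.
  This automaton has $3k+2$ states and recognises $L$. It is
  history-deterministic: if $\Eve$ always chooses the last number read, she
  enters $\D$ at the latest on the first factor $i\#i$.

  Suppose that $\Eve$ plays at random with $m<k$ memory states. Let $\Adam$
  repeatedly draw $i$ uniformly and play $i\#$. If $\Eve$ moves to $r_i$, he
  continues with a number other than $i$. Otherwise he continues with $i$. In
  both cases she is back in $r$, so the run is rejecting. Let $p_x(i)$ be the
  probability that she moves to $r_i$ on reading $\#$ with memory $x$. In each
  repetition, conditionally on the past, she moves to $r_i$ with probability at
  most $\frac1k\sum_i\sum_xp_x(i)=m/k<1$. Hence the word is almost surely in
  $L$, and she loses. By Fubini's theorem, she also loses against some
  deterministic strategy of $\Adam$. Every randomised resolver thus needs at
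  least $k$ memory states.
\end{example}

\section{Discussion}

Replacing memory by coins shrinks the resolvers of parity automata from an
exponential to a linear number of memory states. The resulting objects can be
guessed and checked, which shows that history-determinism is $\NP$-complete for
nondeterministic and alternating parity automata.

Two questions remain. We do not know whether the bound $n^2$ of
Corollary~\ref{cor:memory} can be lowered to $n$ while keeping the automaton
nondeterministic. For B\"uchi automata, the analogous statement about
determinisation is false \cite{CPT26}. Moreover, Cases 2 and 3 of
Lemma~\ref{lem:embedding} rely on a single least priority deciding acceptance.
Our proof therefore says nothing about Rabin or Streett automata.

\end{document}
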